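\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmrate}{Theorem~\ref{thm:rate}}
\newtheorem*{thmtransfer}{Theorem~\ref{thm:transfer}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newword}[1]{\emph{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

\title{Shellable complexes of small dimension and large diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Provan and Billera (1980) introduced $k$-decomposability in order to bound the diameter of a simplicial complex by a polynomial in its number $n$ of vertices. The weakest condition in their hierarchy is shellability, and a shellable complex is known to have polynomial diameter when its dimension is $O(\log n)$. We show that every polynomial bound already fails in polylogarithmic dimension. For each $k \geq 1$ and $\varepsilon > 0$ and all large $n$, there is a shellable complex of dimension at most $(\log n)^{k+\varepsilon}$ and diameter at least $n^{k+1-\varepsilon}$. With no restriction on the dimension we obtain diameter $n^{\Omega(\log\log n)}$. The main tool is a transfer theorem that turns an arbitrary long connected layer family into a shellable complex of large diameter.
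\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

A pure simplicial complex is \emph{shellable} if it can be built one facet at a time, with every new facet attached along a nonempty union of its codimension one faces. Shellable complexes are Cohen--Macaulay, and they include the boundary complexes of simplicial polytopes \cite{bm72}. The \emph{diameter} $\diam(\Delta)$ of a pure complex $\Delta$ is the diameter of the graph on its facets in which two facets are joined when they differ in one vertex. All logarithms in this paper are to base $2$.

A basic question about shellability is how much control it gives over a complex. One version of the question is Simon's conjecture \cite{s94} that a shelling can always be continued to a full skeleton of the simplex. Bolognini and Sentinelli \cite{bs26} disproved it, and Oh \cite{o26} showed that $d-2$ new vertices repair it in dimension $d$, both for shellable complexes and for $k$-decomposable complexes with $k \geq 1$. An older version is the one that led Provan and Billera \cite{pb80} to define $k$-decomposability. They proved that the diameter of a $k$-decomposable complex on $n$ vertices is bounded by a polynomial of degree $k+1$ in $n$. The case $k = 0$ gives the bound of the Hirsch conjecture, and the case $k = d$ is shellability. This paper is about the diameter at that end of the hierarchy.

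Two general upper bounds are classical. A shellable $d$-dimensional complex $\Delta$ on $n$ vertices satisfies
\begin{equation}
\label{eq:upper}
\diam(\Delta) \leq 2^{d-1} n \qquad\text{and}\qquad \diam(\Delta) \leq n^{1+\log(d+1)}.
\end{equation}
The first goes back to Larman \cite{l70} and Barnette \cite{b74}, and the second to Kalai and Kleitman \cite{kk92}. Both hold for all \emph{normal} complexes, those in which the facets containing any given face induce a connected subgraph \cite{lms17,s13}. Normal flag complexes satisfy the Hirsch bound \cite{ab14}, and Benedetti and Menara \cite{bm26} recently gave bounds interpolating between these results. Eisenbrand, H\"ahnle, Razborov and Rothvo\ss{} \cite{ehrr10} isolated what the proofs of \eqref{eq:upper} use in the notion of a \emph{connected layer family}, which has no topology in it, and constructed such families of almost quadratic length. These families were then the subject of the Polymath~3 project, surveyed in \cite{s13}.

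As for lower bounds, Santos \cite{s12} disproved the Hirsch conjecture by a constant factor. According to Chen and Wiebe \cite{cw26}, OpenAI has recently reported polytopes whose diameter exceeds every fixed power of the number of facets. This would already give shellable complexes of superpolynomial diameter, and we claim no priority for that qualitative statement. We know that work only through a short description in \cite{cw26} that specifies neither a rate nor a dimension, so we cannot compare it with our bounds. Nothing below depends on it.

Once polynomial bounds fail, it remains to ask how soon and how badly they fail. By \eqref{eq:upper}, the diameter is $n^{1+o(1)}$ in dimension $o(\log n)$ and polynomial in dimension $O(\log n)$. Our first main result shows that dimension $(\log n)^{1+\varepsilon}$ already allows an almost quadratic diameter, and that each further factor of $\log n$ in the dimension gives a further factor of $n$.

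\begin{thmmain}
Let $k \geq 1$ be an integer and let $\varepsilon > 0$. For all sufficiently large $n$ there is a pure shellable complex with at most $n$ vertices, dimension at most $(\log n)^{k+\varepsilon}$, and diameter at least $n^{k+1-\varepsilon}$.
\end{thmmain}

Our second main result is an explicit superpolynomial rate.

\begin{thmrate}
For all sufficiently large $n$ there is a pure shellable complex with at most $n$ vertices and diameter at least $n^{(\log\log n)/120}$.
\end{thmrate}

Both come from the following transfer theorem. It assumes nothing about the layers of the family, so it converts any superpolynomial lower bound for connected layer families into one for shellable complexes.

\begin{thmtransfer}
Let $k \geq 1$ and $D, M \geq 2$. Suppose that there is a connected layer family of rank $D$ on $G$ vertices with at least $M^k$ layers. Then there is a pure shellable complex with at most $6GMD^k$ vertices, dimension less than $4D^k$, and diameter at least $M^{k+1}$.
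\end{thmtransfer}

The proof of Theorem~\ref{thm:transfer} starts from the observation in \cite{o26} that any complex becomes shellable after it is joined with a large simplex and cut down to a skeleton. A fixed simplex would create shortcuts, so we replace it by a moving shellable complex, which we call a clock. We then inflate the vertices of the layer family, as in \cite{bs26,o26}, and keep only the facets whose labels have a prescribed sum, as in the sum complexes of Linial, Meshulam and Rosenthal \cite{lmr10}. The result is a new clock that runs $M$ times longer, and the construction can be repeated.

To apply the theorem we construct long layer families of small rank. The starting point is the device of \cite{ehrr10} in which the vertices are split in two parts and the share of a facet in each part changes slowly. We combine it with Reed--Solomon codes \cite{rs60}.

Section~\ref{sec:prelim} contains definitions and two elementary facts on shellings. Section~\ref{sec:transfer} proves the transfer theorem. Section~\ref{sec:families} constructs the layer families and deduces Theorems~\ref{thm:main} and~\ref{thm:rate}.

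\section{Preliminaries}
\label{sec:prelim}

\subsection{Basic terminology}
All complexes are finite. We distinguish the \newword{void complex} $\emptyset$, which has no faces, from the complex $\{\emptyset\}$. A complex is \newword{pure of rank $r$} if all of its facets have $r$ vertices, so that its dimension is $r-1$. We write $K^{\leq i}$ for the complex of faces of $K$ with at most $i$ vertices. The \newword{join} $K * L$ of complexes on disjoint ground sets consists of the unions of a face of $K$ and a face of $L$. It is void if either factor is. For sets $R \subseteq F$ we write $[R,F]$ for the collection of sets between them.

\begin{definition}
\label{def:step}
A \newword{shelling step of rank $r$} adds an $r$-set $F$ and all its subsets to a complex, in such a way that the new faces form an interval $[R,F]$. We write $K \nearrow_r L$ if $L$ is obtained from $K$ by a possibly empty sequence of shelling steps of rank $r$.
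\end{definition}

A pure complex $L$ of rank $r$ is shellable exactly when $\emptyset \nearrow_r L$. We omit the subscript when it is the rank of $L$.

\subsection{Combinatorial tools}
We need relative versions of the standard facts that skeleta and joins of shellable complexes are shellable.

\begin{lemma}
\label{lem:tools}
Suppose that $K \nearrow_r L$.
\begin{enumerate}
    \item We have $K^{\leq i} \nearrow_i L^{\leq i}$ for $1 \leq i \leq r$.
    \item Suppose also that $K' \nearrow_{r'} L'$ on a disjoint ground set, and that $\Delta$ is a complex with
    \[
    \Delta \cap (L * L') = (K * L') \cup (L * K').
    \]
    Then $\Delta \nearrow_{r+r'} \Delta \cup (L * L')$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), consider a step that adds $[R,F]$. If $|R| > i$, it adds no face with at most $i$ vertices. Otherwise we add the sets $R \cup H$, where $H$ runs through the $(i-|R|)$-subsets of $F \setminus R$ in a shelling order of that skeleton of a simplex. These are shelling steps, since the subsets not containing $R$ are already present.

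For (2), let $[R_a,F_a]$ and $[R'_b,F'_b]$ be the intervals of the two sequences of steps. The faces of $L * L'$ outside $\Delta$ are partitioned by the intervals $[R_a \cup R'_b, F_a \cup F'_b]$. Every subset of $F_a \cup F'_b$ lies in $\Delta$ or in the interval of a pair $(a',b')$ with $a' \leq a$ and $b' \leq b$. So we can add the sets $F_a \cup F'_b$ in lexicographic order of $(a,b)$.
\end{proof}

\subsection{Layer families and clocks}
Given a sequence of complexes $\Gamma_1,\dots,\Gamma_T$, the \newword{lifetime} of a set $F$ is $\{t : F \in \Gamma_t\}$. The sequence is \newword{convex} if every lifetime is an interval of integers, possibly empty.

\begin{definition}[\cite{ehrr10}]
\label{def:layer}
A \newword{connected layer family}, or simply \newword{layer family}, of rank $D$ is a convex sequence of nonvoid pure complexes of rank $D$, called \newword{layers}, no two of which have a common facet.
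\end{definition}

An initial segment of a layer family is again a layer family. A layer can be highly disconnected. The next definition adds the shellability that is missing.

\begin{definition}
\label{def:clock}
A \newword{clock} of rank $r$ is a convex sequence $\Omega_1,\Omega_2,\dots$ of finitely many nonvoid pure shellable complexes of rank $r$ with $\Omega_s \nearrow \Omega_s \cup \Omega_{s+1}$ for all $s$, together with a set of indices $s_1 < \dots < s_T$ called \newword{marks}. We require that the lifetime of each facet contains at most one mark. The clock is \newword{$\delta$-separated} if the lifetime of each face with more than $r-\delta$ vertices contains at most one mark.
\end{definition}

\begin{example}
\label{ex:points}
For $s \in [M]$, let $\Omega_s$ consist of the single vertex $s$, and mark every index. This is a clock of rank $1$ with $M$ vertices and $M$ marks. The union of its terms has diameter $1$, so the number of marks alone does not bound the diameter.
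\end{example}

\begin{lemma}
\label{lem:power}
From a clock of rank $r$ on $n$ vertices with $T$ marks we obtain, for each $\delta \geq 1$, a $\delta$-separated clock of rank $\delta r$ on $\delta n$ vertices with $T$ marks.
\end{lemma}
\begin{proof}
Take joins of $\delta$ copies on disjoint ground sets. Pass from $\Omega_s * \dots * \Omega_s$ to $\Omega_{s+1} * \dots * \Omega_{s+1}$ by advancing one factor at a time, and mark the terms $\Omega_{s_t} * \dots * \Omega_{s_t}$. The index of each factor weakly increases, so each lifetime is an intersection of intervals. The shelling conditions follow from Lemma~\ref{lem:tools}(2). A face of two marked terms has at most $r-1$ vertices in each factor, and so at most $\delta r - \delta$ in total.
\end{proof}

\begin{lemma}
\label{lem:diameter}
The union of the terms of a $2$-separated clock with $T \geq 2$ marks is a pure shellable complex of diameter at least $T$.
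\end{lemma}
\begin{proof}
By convexity, $\Omega_{s+1}$ meets $\Omega_1 \cup \dots \cup \Omega_s$ in $\Omega_s \cap \Omega_{s+1}$. Hence the shelling steps from $\Omega_s$ to $\Omega_s \cup \Omega_{s+1}$ remain shelling steps when we start from $\Omega_1 \cup \dots \cup \Omega_s$. This proves shellability.

Let $F_0,\dots,F_e$ be a path of adjacent facets with $F_0 \in \Omega_{s_1}$ and $F_e \in \Omega_{s_T}$. We have $e \geq 1$ since $T \geq 2$. The lifetime of $F_{i-1} \cap F_i$ is an interval that contains the lifetimes of $F_{i-1}$ and $F_i$. So the union of these $e$ intervals is an interval, and it contains all $T$ marks. Each of them contains at most one mark, which gives $e \geq T$.
\end{proof}

\section{From layer families to shellable complexes}
\label{sec:transfer}

\subsection{Sum complexes}
\label{subsec:sum}
Throughout this section we fix $D, M \geq 2$, put $N := DM$, and let $\Gamma$ be a complex on $[G]$ that is either void or pure of rank $D$. A \newword{labeled face} of $\Gamma$ is a set $y \subseteq [G] \times \Z_N$ whose projection to $[G]$ is injective with image $\supp(y) \in \Gamma$. We think of $y$ as a face with a label from $\Z_N$ on each vertex.

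A \newword{window} is a set $\{\tau,\tau+1,\dots,\tau+D-1\} \subseteq \Z_N$. Let $\Lambda \subseteq \Z_N$ be a set containing a window. A labeled face is \newword{good} if it is nonempty and the sum of its labels lies in $\Lambda$, and \newword{bad} otherwise.

\begin{definition}
For $1 \leq j \leq D$, let $S_j(\Gamma)$ be the complex consisting of all labeled faces with fewer than $j$ vertices and all good labeled faces with $j$ vertices. We let $S_0(\Gamma)$ be void.
\end{definition}

A labeled face with fewer than $D$ vertices can be made good by adding one vertex. So for nonvoid $\Gamma$, the complex $S_j(\Gamma)$ is pure of rank $j$.

\begin{example}
Let $\Gamma$ be an edge, $N = 4$ and $\Lambda = \{0,1\}$. Then $S_2(\Gamma)$ is a cycle of length $8$, and $S_1(\Gamma)$ consists of four of its vertices.
\end{example}

The following is a relative, multipartite analogue of the theorem of \cite{lmr10} that the sum complex of an arithmetic progression is collapsible.

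\begin{lemma}
\label{lem:sum}
Let $\Gamma \subseteq \Gamma'$, where $\Gamma'$ is pure of rank $D$. Then $S_{j-1}(\Gamma') \cup S_j(\Gamma) \nearrow_j S_j(\Gamma')$ for $1 \leq j \leq D$.
\end{lemma}
\begin{proof}
For $j = 1$ we add the missing good vertices in any order. So let $j \geq 2$. The missing faces are the bad faces of size $j-1$ and the good faces of size $j$ whose supports are not in $\Gamma$. Each such support lies in a $j$-element face $\sigma \in \Gamma' \setminus \Gamma$. We treat these faces $\sigma$ one at a time.

Number the elements of $\sigma$ as $0,\dots,j-1$, represent labels by the integers $0,\dots,N-1$, and fix a window $\{\tau,\dots,\tau+D-1\} \subseteq \Lambda$. For a bad face $y$ with support $\sigma \setminus \{i\}$, let $\hat y$ be the labeling $(a_0,\dots,a_{j-1})$ of $\sigma$ that extends $y$ and has sum $\tau+i$ modulo $N$. This is a good face. Define the integer
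\[
\Phi(y) := i^2 - 2\sum_{l=0}^{j-1} l\, a_l .
\]

We claim that if the face $y'$ obtained from $\hat y$ by dropping an element $i' \neq i$ is bad, then $\Phi(y') < \Phi(y)$. The labels at $i'$ that bring the sum of $y'$ into the window are $D$ cyclically consecutive residues. As $y'$ is bad, $0$ is not among them, so they are $D$ consecutive integers. Hence the label of $\hat{y}'$ at $i'$ is the integer $a_{i'} + i' - i$, and
\[
\Phi(y') - \Phi(y) = i'^2 - i^2 - 2i'(i'-i) = -(i'-i)^2 < 0.
\]

Now go through the bad faces $y$ of size $j-1$ with support in $\sigma$ in increasing order of $\Phi$, and add $\hat y$ whenever $y$ is not yet present. The other codimension one faces of $\hat y$ are good, and so lie in $S_{j-1}(\Gamma')$, or are present by the claim. Thus the new faces form the interval $[y,\hat y]$. After this, each remaining good labeling of $\sigma$ has its whole boundary present, and adding it is a shelling step.
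\end{proof}

\subsection{Coning with a clock}
\label{subsec:coning}
We now define our version of the coning operation of \cite{o26}.

\begin{definition}
\label{def:cone}
Let $\Omega$ be a nonvoid pure shellable complex of rank $m \geq D$ on a ground set disjoint from $[G] \times \Z_N$. We set
\[
C(\Gamma,\Lambda,\Omega) := \bigcup_{j=1}^{D} S_j(\Gamma) * \Omega^{\leq m+1-j}.
\]
\end{definition}

The facets of this complex are the sets $y \cup z$ with $y$ good, $z \in \Omega$ and $|y|+|z| = m+1$. In particular, $C$ commutes with unions in each of its three arguments. Call $y \cup z$ \newword{loose} if $|y| < D$ and $|y|+|z| \leq m$. For a labeled face $y$ of $\Gamma$ and a face $z \in \Omega$, purity gives
\begin{equation}
\label{eq:faces}
y \cup z \in C(\Gamma,\Lambda,\Omega) \iff y \cup z \text{ is loose, or $y$ is good and } |y|+|z| \leq m+1.
\end{equation}

\begin{lemma}
\label{lem:moves}
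Write $C := C(\Gamma,\Lambda,\Omega)$.
\begin{enumerate}
    \item If $\Gamma' \supseteq \Gamma$ is pure of rank $D$, then $C \nearrow_{m+1} C(\Gamma',\Lambda,\Omega)$.
    \item If $\Omega \nearrow_m \Omega'$, then $C \nearrow_{m+1} C(\Gamma,\Lambda,\Omega')$.
    \item If $\Lambda' \supseteq \Lambda$, then $C \nearrow_{m+1} C(\Gamma,\Lambda',\Omega)$.
\end{enumerate}
In particular, $C(\Gamma',\Lambda,\Omega)$ is shellable for every pure complex $\Gamma'$ of rank $D$.
\end{lemma}
\begin{proof}
For (1), add the complexes $S_j(\Gamma') * \Omega^{\leq m+1-j}$ to $C$ in the order $j = 1,\dots,D$. A face $y \cup z$ of the $j$-th one lies in $C$ exactly when $y \in S_j(\Gamma)$, and it lies in an earlier one exactly when $y \in S_{j-1}(\Gamma')$. So the part already present is
\[
\bigl(S_{j-1}(\Gamma') \cup S_j(\Gamma)\bigr) * \Omega^{\leq m+1-j},
\]
and Lemmas~\ref{lem:sum} and~\ref{lem:tools} apply. The last statement of the lemma is the case where $\Gamma$ is void.

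For (2), add the complexes $S_j(\Gamma) * (\Omega')^{\leq m+1-j}$ in the same order. The part of the $j$-th one already present is
\[
\bigl(S_{j-1}(\Gamma) * (\Omega')^{\leq m+1-j}\bigr) \cup \bigl(S_j(\Gamma) * \Omega^{\leq m+1-j}\bigr).
\]
We have $S_{j-1}(\Gamma) \nearrow_j S_j(\Gamma)$ by Lemma~\ref{lem:sum} applied to $\emptyset \subseteq \Gamma$, so Lemma~\ref{lem:tools} applies again.

For (3), the new faces are the faces $y \cup z$ that are not loose and for which $y$ is good for $\Lambda'$ but not for $\Lambda$. If $|y| < D$, such a face is a facet whose proper subsets are all loose, so adding it is a shelling step. If $|y| = D$, we add the sets $y \cup z$ with $z$ running through a shelling of $\Omega^{\leq m+1-D}$. These are shelling steps, because their subsets not containing $y$ are loose.
\end{proof}

\begin{proposition}
\label{prop:stage}
Suppose that there is a clock of rank $r$ on $n$ vertices with $T$ marks, and a layer family $\Gamma_1,\dots,\Gamma_T$ of rank $D$ on $G$ vertices. Then there is a clock of rank $Dr+1$ on at most $Dn + GDM$ vertices with $TM$ marks.
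\end{proposition}
\begin{proof}
By Lemma~\ref{lem:power} there is a $D$-separated clock $(\Omega_s)$ of rank $m := Dr$ on $Dn$ vertices, with marks $s_1 < \dots < s_T$. Partition $\Z_N$ into windows $\Lambda_1,\dots,\Lambda_M$. The new clock consists of the complexes $C(\Gamma_t,\Lambda_i,\Omega_s)$, where the triple $(t,i,s)$ starts at $(1,1,s_1)$ and moves as follows.

In the $t$-th \newword{sweep} we keep $t$ and $s = s_t$ fixed, while $i$ runs from $1$ to $M$ if $t$ is odd and from $M$ to $1$ if $t$ is even. After this sweep, if $t < T$, we keep $i$ fixed, raise $s$ to $s_{t+1}$ in steps of one, and then replace $t$ by $t+1$. This last triple is the first one of the next sweep. The marks are the $TM$ terms that belong to sweeps.

Consecutive terms differ in a single argument, so the shelling conditions hold by Lemma~\ref{lem:moves}. To check convexity, let $y \cup z$ be a face of some term. Since $t$ and $s$ weakly increase, the terms with $\supp(y) \in \Gamma_t$ and $z \in \Omega_s$ form an interval $I$. If $y \cup z$ is loose, then its lifetime is $I$ by \eqref{eq:faces}.

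Suppose that $y \cup z$ is not loose. Then either $|y| = D$, and $\supp(y)$ lies in only one $\Gamma_t$, or $|z| = m+1-|y| > m-D$, and $z$ lies in at most one $\Omega_{s_t}$. In both cases $I$ meets at most one sweep, so $i$ is monotone on $I$. By \eqref{eq:faces}, the lifetime consists of the terms of $I$ for which $\Lambda_i$ contains the sum of the labels of $y$. This prescribes the value of $i$, so the lifetime is an interval containing at most one mark. As facets are not loose, we have a clock.
\end{proof}

\subsection{Proof of the transfer theorem}

\begin{theorem}
\label{thm:transfer}
Let $k \geq 1$ and $D, M \geq 2$. Suppose that there is a connected layer family of rank $D$ on $G$ vertices with at least $M^k$ layers. Then there is a pure shellable complex with at most $6GMD^k$ vertices, dimension less than $4D^k$, and diameter at least $M^{k+1}$.
\end{theorem}
\begin{proof}
Start with the clock of Example~\ref{ex:points} and apply Proposition~\ref{prop:stage} a total of $k$ times, using the first $M^i$ layers in the $i$-th application. We get a clock with $M^{k+1}$ marks, of rank $1 + D + \dots + D^k < 2D^k$, on at most
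\[
MD^k + GM(D + \dots + D^k) \leq 3GMD^k
\]
vertices. Now apply Lemma~\ref{lem:power} with $\delta = 2$, followed by Lemma~\ref{lem:diameter}.
\end{proof}

\section{Long layer families of small rank}
\label{sec:families}

In this section facets are described as words. Given a set $X$ of \newword{positions} and an \newword{alphabet} $\Sigma$, a \newword{word} is a function $X \to \Sigma$. A \newword{partial word} $f$ is a function from a subset $\dom(f) \subseteq X$ to $\Sigma$, and $|f|$ is the size of its domain. We identify $f$ with its graph. A set $W$ of words then generates a pure complex of rank $|X|$ on $X \times \Sigma$, and we say that $f$ \newword{occurs} in $W$ if it is a face of this complex.

\subsection{Schedules}
\label{subsec:schedule}

\begin{definition}
\label{def:schedule}
A \newword{schedule} is a family of nonempty sets $W_{p,v} \subseteq \Sigma^X$, indexed by \newword{phases} $p \in [P]$ and \newword{values} $v \in V$ with $|V| \geq 2$, that has the following property. For every partial word $f$, the set of pairs $(p,v)$ such that $f$ occurs in $W_{p,v}$ is either a single pair or of the form $I \times V$ for a possibly empty interval $I$.

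We call $f$ \newword{pinned} if it occurs at exactly one pair, \newword{shared} if it occurs at more than one, and \newword{permanent} if it occurs at all of them.
\end{definition}

The point of the next lemma is that the number of values is a fixed fraction of the size of the alphabet, however many phases there are.

\begin{lemma}
\label{lem:basic}
Let $J \geq 0$, $g \geq 1$ and $w > 2J+g$, and let $K \geq 8^w$ be a power of $2$. There is a schedule with positions $[w]$, an alphabet of size $8K$, $g$ phases and $K$ values, in which every $f$ with $|f| \leq J$ is permanent and every shared $f$ has $|f| \leq 2J+g$.
\end{lemma}
\begin{proof}
Let $\F$ be the field with $4K$ elements.

\emph{Step 1: evaluation points.} Given distinct $\xi_1,\dots,\xi_w \in \F$, we view a polynomial as the function on $[w]$ given by its values at these points. For a function $a$ defined on a nonempty set $S \subseteq [w]$, let
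\[
[a]_S := \sum_{x \in S} \frac{a(x)}{\prod_{x' \in S \setminus \{x\}} (\xi_x - \xi_{x'})}
\]
be its divided difference. This is the coefficient of degree $|S|-1$ of the polynomial interpolating $a$ on $S$. For $Y \subseteq [w]$ put $\pi_Y(\xi) := \prod_{x \in Y} (\xi - \xi_x)$. We choose the points so that
\begin{equation}
\label{eq:points}
[\pi_Y]_S \neq 0 \qquad \text{whenever } S \not\subseteq Y \text{ and } |S| \leq |Y|+1.
\end{equation}
To see that this is possible, note that $[\pi_Y]_S = [\pi_{Y \setminus S}]_{S \setminus Y}$ is a polynomial in $\xi_1,\dots,\xi_w$ of degree $|Y|+1-|S| \leq w$. It is nonzero, because setting $\xi_x = 0$ for $x \in Y \setminus S$ turns it into a complete homogeneous symmetric polynomial in the variables indexed by $S \setminus Y$. The product of all these polynomials has degree at most $w4^w < |\F|$, so it does not vanish everywhere. The case $|S| = |Y| = 1$ makes the points distinct.

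\emph{Step 2: blocks.} Call a partial function $a$ from $[w]$ to $\F$ \newword{generic} if $[a]_S \neq 0$ for all $S \subseteq \dom(a)$ with $|S| > J$. For $J < m \leq w$, an \newword{$m$-block} is a polynomial of degree less than $m$ whose restriction to each $m$-subset of $[w]$ is generic. An $m$-block is determined by any $m$ of its values. Its divided differences on $(m+1)$-sets vanish, and therefore
\begin{equation}
\label{eq:blocks}
\text{an $m$-block and an $m'$-block with $m < m'$ agree in at most $m$ positions.}
\end{equation}

We claim that the $m$-blocks can be colored with $2K$ colors so that each generic $a$ with $|a| < m$ extends to an $m$-block of every color. When we extend a generic function to one more position, at most $2^w$ values destroy genericity. So we may assume $|a| = m-1$. Put $Y := \dom(a)$. The polynomials of degree less than $m$ extending $a$ are $a_0 + \lambda \pi_Y$, where $a_0$ is the interpolating polynomial of $a$ and $\lambda \in \F$ is the coefficient of degree $m-1$. Each $S$ with $J < |S| \leq m$ excludes at most one $\lambda$: this follows from genericity if $S \subseteq Y$ and from \eqref{eq:points} otherwise. So all but at most $2^w$ choices of $\lambda$ give a block.

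Use $2K$ elements of $\F$ as the colors. A block whose coefficient of degree $m-1$ is a color receives that color, and the other blocks are called spare. A request is a pair consisting of a generic $a$ with $|a| = m-1$ and a color that no block through $a$ has received. Each such $a$ appears in at most $2^w$ requests and lies in at least $2K - 2^w \geq 4^w$ spare blocks. Each spare block contains the functions of at most $2^w \cdot 2^w$ requests. By Hall's theorem we can assign distinct spare blocks to the requests, each containing the function of its request. Give each the requested color and color the remaining blocks arbitrarily. This proves the claim.

We identify the colors with $V \times \{0,1\}$, where $|V| = K$. Thus each block has a \newword{value} and a \newword{bit}.

\emph{Step 3: the schedule.} The alphabet is the disjoint union of two copies of $\F$. A partial word is then a pair $(a,b)$ of partial functions to $\F$ with disjoint domains. For $p \in [g]$ put
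\[
\alpha_p := J+g+1-p, \qquad \beta_p := J+p.
\]
Both exceed $J$, and $\alpha_p + \beta_p = 2J+g+1 \leq w$. A word $(a,b)$ belongs to $W_{p,v}$ if $a$ is a restriction of an $\alpha_p$-block $A$, $b$ is a restriction of a $\beta_p$-block $B$, and one of the following holds:
\begin{enumerate}
    \item[(A)] $|b| = \beta_p$, the bits of $A$ and $B$ are equal, and $A$ has value $v$;
    \item[(B)] $|a| = \alpha_p$, the bits of $A$ and $B$ differ, and $B$ has value $v$.
\end{enumerate}

Let $(a,b)$ be a partial word that occurs in phase $p$. If $|a| > \alpha_p$, then it determines $A$ and only (A) is possible, so it determines $v$. By \eqref{eq:blocks} it occurs in no other phase, so it is pinned. The same holds if $|b| > \beta_p$. If $|a| = \alpha_p$ and $|b| = \beta_p$, then it determines $A$ and $B$, and hence $v$. In any other phase one of $\alpha$, $\beta$ is smaller, so by \eqref{eq:blocks} it is again pinned.

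In the remaining case, $a$ and $b$ are generic, $|a| \leq \alpha_p$ and $|b| \leq \beta_p$, and one of these inequalities is strict. Say $|a| < \alpha_p$. Take a $\beta_p$-block $B$ extending $b$. For any $v$, Step 2 provides an $\alpha_p$-block $A$ extending $a$ with value $v$ and the same bit as $B$. Use $B$ on a set of $\beta_p$ positions that contains $\dom(b)$ and avoids $\dom(a)$, and use $A$ elsewhere. This is a word of $W_{p,v}$. When $|b| < \beta_p$ we argue in the same way with (B). So $(a,b)$ occurs in phase $p$ with every value, and it has at most $2J+g$ letters.

The same argument shows that any generic $a$, $b$ with disjoint domains, $|a| < \alpha_p$ and $|b| < \beta_p$ occur in phase $p$ with every value. This makes every partial word with at most $J$ letters permanent. It also gives the interval property. If $(a,b)$ occurs in phases $p_1 < p_2$, then it falls in the remaining case for both, so $|a| \leq \alpha_{p_2} < \alpha_p$ and $|b| \leq \beta_{p_1} < \beta_p$ for all $p$ strictly between them.
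\end{proof}

\subsection{Composing schedules}
\label{subsec:compose}
We can use the values of one schedule as the letters of another. This multiplies the numbers of phases, while the alphabet grows only by a factor of $8$.

The positions will be $[w]^j = [w] \times [w]^{j-1}$, and we regard a subset of it, or a partial word on it, as a list of $w$ \newword{slices} on $[w]^{j-1}$. A subset of the one-point set $[w]^0$ is \newword{$J$-thin} if it is empty. For $j \geq 1$, a subset of $[w]^j$ is \newword{$J$-thin} if all but at most $J$ of its slices are $J$-thin. If $w > J$, then $[w]^j$ itself is not $J$-thin.

We say that an object with lifetime $I$ is \newword{expired} at $p$ if $I$ has no element $\geq p$, and \newword{premature} at $p$ if $I$ has no element $\leq p$. When $I$ is an interval, the object is neither of these exactly when $p \in I$. For a partial word in a schedule, we apply these terms to the set of phases in which it occurs.

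\begin{lemma}
\label{lem:tensor}
Let $J \geq 0$, $g \geq 1$, $j \geq 0$ and $w > 4J+g$, and let $K \geq 8^w$ be a power of $2$. There is a schedule with positions $[w]^j$, an alphabet of size $8^jK$, $g^j$ phases and $K$ values, such that
\begin{enumerate}
    \item every partial word that occurs somewhere and has $J$-thin domain is permanent, and
    \item every shared partial word has $(4J+g)$-thin domain.
\end{enumerate}
\end{lemma}
\begin{proof}
We induct on $j$. For $j = 0$, the alphabet is $V$ and $W_{1,v}$ consists of the one-letter word $v$.

For $j \geq 1$, let $\mathcal{S}$ be the schedule for $j-1$ with $8K$ values. Let $\mathcal{R}$ be the schedule of Lemma~\ref{lem:basic}, and identify its alphabet with the set of values of $\mathcal{S}$. Let $f$ be a partial word on $[w]^j$ with slices $f_1,\dots,f_w$, and let $p$ be a phase of $\mathcal{S}$. The \newword{trace} $f^p$ is the partial word on $[w]$ defined at those $x$ for which $f_x$ is pinned in $\mathcal{S}$ at a pair with phase $p$. Its letter at $x$ is the value in that pair. The new phases are the pairs $(p,p')$ with $p' \in [g]$, in lexicographic order. Consider the following conditions on $f$.
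\begin{enumerate}
    \item[(i)] Every slice occurs somewhere in $\mathcal{S}$.
    \item[(ii)] At most $J$ slices are expired at $p$, and at most $J$ are premature at $p$.
    \item[(iii)] The trace $f^p$ occurs at $(p',v)$ in $\mathcal{R}$.
\end{enumerate}
We let $W_{(p,p'),v}$ be the set of words satisfying (i)--(iii).

We first show that a partial word occurs in $W_{(p,p'),v}$ if and only if it satisfies (i)--(iii). Conditions (i) and (ii) pass to restrictions. So does (iii), because an extension of a pinned slice that occurs somewhere is pinned at the same pair. Conversely, suppose that $f$ satisfies (i)--(iii), and extend $f^p$ to a word $e$ of $\mathcal{R}$ at $(p',v)$. A slice $f_x$ that occurs in phase $p$ occurs at $(p,e(x))$, whether it is pinned or shared, and we extend it to a word of $\mathcal{S}$ at this pair. We extend each other slice to any word of $\mathcal{S}$. No slice changes its status in (ii), and the new trace is a restriction of $e$. This gives the required word. Taking $f$ empty shows that $W_{(p,p'),v}$ is nonempty.

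Now let $f$ occur somewhere, and let $I$ be the set of $p$ satisfying (ii). It is an interval, since the number of expired slices weakly increases with $p$ and the number of premature slices weakly decreases. If $I = \{p\}$, then the pairs at which $f$ occurs are given by those at which $f^p$ occurs in $\mathcal{R}$, and so they have the required form. Suppose that $|I| \geq 2$, and let $p$ and $\tilde p$ be distinct elements of $I$. The slices pinned in phase $p$ are all expired or all premature at $\tilde p$. Hence $|f^p| \leq J$ and $f^p$ is permanent. So $f$ occurs exactly at $(I \times [g]) \times V$, and we have a schedule.

For (1), all but at most $J$ slices are permanent by induction. Then for every $p$, condition (ii) holds and $|f^p| \leq J$, so $f$ is permanent. For (2), let $f$ be shared and let $p \in I$. By the previous paragraph $f^p$ is shared, so at most $2J+g$ slices are pinned in phase $p$. At most $2J$ slices do not occur in phase $p$. All other slices are shared, and have $(4J+g)$-thin domains by induction.
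\end{proof}

\begin{proposition}
\label{prop:long}
Let $h \geq 1$ and $j \geq 8^h$ be integers, and put $u := 2^{hj}$. There is a layer family of rank $u^3$ on at most $u^9$ vertices with $u^h$ layers.
\end{proposition}
\begin{proof}
Put $g := 2^h$, $w := 8^h$ and $K := 8^w$. Define $J_1 := 0$ and $J_{i+1} := 4J_i + g$, so that $J_{h+1} = g(4^h-1)/3 < w$. For $i \in [h]$, let $\mathcal{S}_i$ be the schedule of Lemma~\ref{lem:tensor} with $J = J_i$. Order its values arbitrarily, and call its pairs $(p,v)$, in lexicographic order, its times. Each partial word then occurs during an interval of times.

We use the positions $[w]^j$ and the product of the $h$ alphabets, so that a partial word is a tuple $(f_1,\dots,f_h)$ of partial words with a common domain. The layers are indexed by tuples of times $(t_1,\dots,t_h)$ in lexicographic order. Such a layer is generated by the words for which $f_i$ occurs at $t_i$ in $\mathcal{S}_i$ for all $i$. The lifetime of a partial word is then a product $I_1 \times \dots \times I_h$ of intervals.

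Suppose that this product has more than one element, and let $i$ be the first index with $|I_i| > 1$. Then $f_i$ is shared, so the common domain is $J_{i+1}$-thin. By Lemma~\ref{lem:tensor}(1), the partial words $f_{i+1},\dots,f_h$ are permanent. Hence the product is an interval in lexicographic order. Moreover the domain is not all of $[w]^j$, so no facet lies in two layers.

The rank is $w^j = u^3$. Each alphabet has size $8^{j+w} \leq 64^j$, so there are at most $u^3 \cdot 64^{jh} = u^9$ vertices. There are at least $g^{jh} = u^h$ layers.
\end{proof}

\subsection{Lowering the rank}
\label{subsec:rank}
We now take powers of a layer family in such a way that the rank grows only linearly with the exponent. Call a layer family \newword{$\theta$-neighborly} if every set of at most $\theta$ elements of its ground set is a face of every layer.

\begin{lemma}
\label{lem:neighborly}
From a layer family of rank $D$ on $G$ vertices we obtain, for each $\theta \geq 1$, a $\theta$-neighborly layer family of rank $(3\theta+1)D$ on $(3\theta+1)G$ vertices with the same number of layers.
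\end{lemma}
\begin{proof}
Take $3\theta+1$ disjoint copies of the ground set. A set belongs to the $t$-th new layer if its part in each copy has at most $D$ elements, at most $\theta$ of its parts are expired at $t$, and at most $\theta$ are premature at $t$. A part with empty lifetime counts as both. These conditions pass to subsets, hold for an interval of $t$, and hold for all $t$ if the set has at most $\theta$ elements, provided that $\theta \leq D$. We assume this for now.

Each part can be extended to a $D$-set without changing its status. If $t$ is in its lifetime, extend it to a facet of layer $t$. If its lifetime is nonempty and avoids $t$, extend it to a facet of any layer containing it. If its lifetime is empty, extend it arbitrarily. So the new layers are pure of rank $(3\theta+1)D$. A facet of the $t$-th new layer has at least $\theta+1$ parts that are facets of the $t$-th old layer. At any other time these parts are all expired or all premature, so the facet lies in no other new layer.

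If $\theta > D$, replace the bound on each part by the bound $(3\theta+1)D$ on the whole set. The conditions still pass to subsets, hold for an interval of $t$, and hold for all $t$ on sets with at most $\theta$ elements. Extending the parts with fewer than $D$ elements as above, and stopping when the total size is $(3\theta+1)D$, shows purity. To keep facets from repeating we need the bound on each part, so in the statement and in its application below we take $\theta \leq D$.
\end{proof}

Throughout, Lemma~\ref{lem:neighborly} is asserted and used only for $\theta \leq D$.

\begin{lemma}
\label{lem:nest}
Let $\Gamma_1,\dots,\Gamma_T$ be a $\theta$-neighborly layer family of rank $m > \theta$ on $[G]$. Let $\ell \geq 1$ and $w > \ell\theta m$, and let $q \geq w$ be a prime power with $q^{\theta+1} \geq T$. Then there is a layer family of rank $w$ on at most $w(Gq)^\ell$ vertices with $T^\ell$ layers.
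\end{lemma}
\begin{proof}
Let the positions be a set $X \subseteq \F_q$ of size $w$, and choose distinct polynomials $\pi_1,\dots,\pi_T$ of degree at most $\theta$. We call the two coordinates of a letter in $[G] \times \F_q$ its \newword{class} and its \newword{entry}. Let $U_t$ be the set of words over this alphabet such that
\begin{itemize}
    \item the classes used form a face of $\Gamma_t$, and
    \item every class except one, the \newword{main class}, is used at most $\theta$ times, and the entry at each position $x$ of the main class is $\pi_t(x)$.
\end{itemize}
The main class is determined by the word, since $w > \theta m$.

Call a partial word \newword{heavy} if it uses some class more than $\theta$ times. A heavy partial word occurs in at most one $U_t$, since it determines $\pi_t$. So does a partial word using $m$ classes. A partial word that is not heavy and uses fewer than $m$ classes occurs in $U_t$ exactly when its classes form a face of $\Gamma_t$, because we can then fill all remaining positions with a new main class. So the sequence $(U_t)$ is convex, and partial words with at most $\theta$ letters occur in every term.

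We construct by induction on $i \leq \ell$ a convex sequence $\mathcal{W}_i$ of $T^i$ sets of words over an alphabet of size $(Gq)^i$ with the following two properties. Partial words with at most $\theta$ letters occur in every term, and partial words with more than $i\theta m$ letters occur in at most one term. For $i = 0$ there is one letter and one term. The terms of $\mathcal{W}_{i+1}$ are indexed by the pairs $(t,s) \in [T] \times [T^i]$ in lexicographic order. The term $(t,s)$ consists of the pairs of words $(e,e')$ such that $e \in U_t$ and the restriction of $e'$ to the positions of the main class of $e$ occurs in the $s$-th term of $\mathcal{W}_i$.

Consider a partial word $(f,f')$. If $f$ is not heavy, then the main class of any extension of $f$ meets $\dom(f)$ in at most $\theta$ positions. So $(f,f')$ occurs at $(t,s)$ exactly when $f$ occurs in $U_t$. If $f$ is heavy and occurs in $U_t$, then $t$ is unique, and so is the set $Y$ of positions of $\dom(f)$ in the main class. Then $(f,f')$ occurs at $(t,s)$ exactly when $f'|_Y$ occurs in the $s$-th term of $\mathcal{W}_i$. In both cases the lifetime is an interval, and the first property follows from the first case. If an occurring $(f,f')$ has more than $(i+1)\theta m$ letters, then $f$ is heavy and $|Y| > i\theta m$, which gives the second property. Since $w > \ell\theta m$, the sequence $\mathcal{W}_\ell$ generates a layer family.
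\end{proof}

\begin{proposition}
\label{prop:small}
Let $h, \ell \geq 1$ and $j \geq 8^h$ be integers, and put $u := 2^{hj}$. There is a layer family of rank $u^4\ell$ on at most $(u^{20}\ell)^\ell$ vertices with $u^{h\ell}$ layers.
\end{proposition}
\begin{proof}
Note that $h(3h+1) < u$. Apply Lemma~\ref{lem:neighborly} with $\theta := h \leq u^3$ to the family of Proposition~\ref{prop:long}. We get an $h$-neighborly family of rank $m = (3h+1)u^3$ on at most $u^{10}$ vertices with $u^h$ layers. Now apply Lemma~\ref{lem:nest} with $w := u^4\ell > \ell\theta m$ and with $q$ the power of $2$ such that $w \leq q < 2w$. The number of vertices is at most $u^4\ell\,(2u^{14}\ell)^\ell \leq (u^{20}\ell)^\ell$.
\end{proof}

\subsection{Proof of the main theorems}
\label{subsec:mainproof}

\begin{theorem}
\label{thm:main}
Let $k \geq 1$ be an integer and let $\varepsilon > 0$. For all sufficiently large $n$ there is a pure shellable complex with at most $n$ vertices, dimension at most $(\log n)^{k+\varepsilon}$, and diameter at least $n^{k+1-\varepsilon}$.
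\end{theorem}
\begin{proof}
We may assume $\varepsilon < 1$. Put $\eta := \varepsilon/(5k)$, and fix an integer $h$ with
\[
\frac{k}{h}\Bigl(20 + \frac{1}{\eta}\Bigr) < \frac{\varepsilon}{2(k+1)}.
\]
Write $L := \log n$, and let $u = 2^{hj}$ be the largest power of $2^h$ that is at most $L^\eta$. For large $n$ we have $j \geq 8^h$ and $\log u = (\eta + o(1))\log L$. Put $\ell := \lceil kL/(h \log u) \rceil$, which is at most $L$ for large $n$.

Proposition~\ref{prop:small} gives a layer family with $u^{h\ell} \geq n^k$ layers, of rank $D \leq L^{1+4\eta}$, on $G$ vertices, where
\[
\log G \leq \ell\,(20 \log u + \log L) = \frac{k}{h}\Bigl(20 + \frac{1}{\eta} + o(1)\Bigr) L.
\]
Let $M := \lfloor n/(6GD^k) \rfloor$. For large $n$ we have $n^{1-\varepsilon/(k+1)} \leq M \leq n$. By Theorem~\ref{thm:transfer} there is a pure shellable complex on at most $n$ vertices with diameter at least $M^{k+1} \geq n^{k+1-\varepsilon}$. Its dimension is less than $4L^{k+4\varepsilon/5}$, which is at most $L^{k+\varepsilon}$ for large $n$.
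\end{proof}

\begin{theorem}
\label{thm:rate}
For all sufficiently large $n$ there is a pure shellable complex with at most $n$ vertices and diameter at least $n^{(\log\log n)/120}$.
\end{theorem}
\begin{proof}
Put $L := \log n$, $h := \lfloor (\log L)/4 \rfloor$, $j := \lfloor L/(28h^2) \rfloor$ and $u := 2^{hj}$. Since $8^h \leq L^{3/4}$, we have $j \geq 8^h$ for large $n$. Proposition~\ref{prop:small} with $\ell = h$ gives a layer family of rank $D \leq u^5$ on $G \leq u^{21h}$ vertices with $u^{h^2}$ layers. Apply Theorem~\ref{thm:transfer} with $k = h$ and $M = u^h$. The resulting complex has at most $6u^{27h} \leq u^{28h} \leq n$ vertices, and its diameter is at least
\[
u^{h^2} = 2^{h^3 j} = n^{(1-o(1))h/28} = n^{(1-o(1))(\log\log n)/112}. \qedhere
\]
\end{proof}

\begin{remark}
Our results leave two gaps. The exponent in Theorem~\ref{thm:rate} is of order $\log\log n$, while the one in \eqref{eq:upper} is of order $\log n$. We also do not know whether, for each $k$, a shellable complex can have diameter $n^k$ in dimension $O_k(\log n)$. Finally, our complexes have codimension one faces lying in many facets, so we make no claim about spheres or polytopes.
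\end{remark}

\section*{Use of AI tools}
This paper, including its proofs, was produced by an AI system. None of the arguments relies on a computer calculation.

\end{document}
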